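# Linear and non linear stability of the two-species kinetic sheath at a floating wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Vlasov–Poisson–Ampère system for ions and electrons between a plasma core and an insulated absorbing wall. We assume that the injected ions satisfy a Penrose condition, which contains the kinetic Bohm criterion. For every small mass ratio, we prove that the stationary sheath is linearly and non linearly exponentially stable throughout the quasi-neutral regime, with no lower bound on the Debye length. Both species are kinetic, the wall potential is an unknown, and the equilibrium has large amplitude.

## 1. Introduction

An insulated wall that collects a plasma acquires a negative charge, since the light electrons reach it first. Its potential drops until the two fluxes agree. The drop is concentrated in a thin charged layer, the sheath. We show that this state is dynamically stable in the fully kinetic collisionless model.

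We measure lengths in Debye lengths, so that a slab with normalized Debye length $\lambda$ becomes $(0,L)$ with $L=1/\lambda$. With $\varepsilon=\sqrt{m_e/m_i}$, the ion density $f$, the electron density $g$ and the field $E$ solve

$$\partial_tf+v\partial_xf+E\partial_vf=0,\qquad \varepsilon\partial_tg+v\partial_xg-E\partial_vg=0,\qquad \partial_xE=\int(f-g)\,dv. \tag{1.1}$$

Let $M(v)=(2\pi)^{-1/2}e^{-v^2/2}$. The core injects particles and the wall absorbs them:

$$(f,g)(t,0,v)=(\mu(v),n_0M(v))\ \text{ for } v>0,\qquad (f,g)(t,L,v)=0\ \text{ for } v<0. \tag{1.2}$$

The wall keeps the charge that it receives:

$$\partial_tE(t,L)=\int v\,(\varepsilon^{-1}g-f)(t,L,v)\,dv. \tag{1.3}$$

The constant $n_0$ is fixed by neutrality in Section 2. We assume that $0\le\mu\in C_c^\infty(0,\infty)$, that $\int\mu=1$, and that

$$\mathrm{p.v.}\int\frac{\mu'(w)}{w-\zeta}\,dw<1\qquad\text{for every real }\zeta\text{ with }\mu'(\zeta)=0. \tag{1.4}$$

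This is the Penrose condition for ion waves, in the form used for the quasi-neutral limit by Han-Kwan and Rousset [9]. At $\zeta=0$ it is the Bohm criterion $B:=\int\mu\,w^{-2}\,dw<1$.

The stationary sheath of (1.1)–(1.3) was constructed by Badsi, Campos Pinto and Després [3]. Badsi and Grosse [4] proved global well-posedness for $BV$ data. For the stationary problem with thermalized electrons, see also [12].

The stability theorems that we know of remove the dynamics of one species. In [1], Badsi proved linear stability of the electrons with the ions frozen. With thermalized electrons and a prescribed wall potential there are two non linear results:

- Suzuki, Takayama and Zhang [13] treat small wall potentials and cold or very fast ions on the half line.
- Badsi [2] treats a bounded interval when $\|\mu'\|_{L^1}$ is small compared with $\lambda^2$. For a fixed $\mu$ this excludes $\lambda\to0$.

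The coupled system was studied numerically in [5]. Theorems 3.1 and 4.1 below prove its stability for all small $\varepsilon$ and all $L\ge\log(1/\varepsilon)$.

From [2] and [6] we take the observation that all particles leave in bounded time, so that the field solves a delay equation. Its kernel is not small here, and we must locate its spectrum. The equilibrium is discontinuous and is not a decreasing function of the energy. Its amplitude is about $\log(1/\varepsilon)$, and the core may be arbitrarily long. We treat $x$ as the evolution variable and use three arguments.

- An invariant cone of Lorentz type carries the ion response across the sheath. Cone fields are classical [15], and the positivity that we use is that of Cartan's angular invariant [8]. The weights of the cone are the main new ingredient. Near the wall we compare with a diode, in the spirit of Llewellyn [10].
- In the core, the amplitudes of van Kampen's modes [14] and a conserved momentum flux give estimates independent of $L$.
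- An analytic continuation in velocity excludes undamped electron oscillations.

Section 2 describes the equilibrium. Section 3 proves linear stability and Section 4 proves non linear stability.

## 2. The stationary sheath

Put $j=\int w\mu\,dw$. For small $\varepsilon$, neutrality at $x=0$ and equality of the fluxes read

$$n_0\int_{-w_c}^\infty M=1,\qquad n_0M(w_c)=\varepsilon j .$$

They determine $n_0=1+O(\varepsilon)$ and the potential drop $\Phi_L=w_c^2/2=\log(1/\varepsilon)+O(1)$. For $0\le\Phi\le\Phi_L$ set $v_i=\sqrt{w^2+2\Phi}$ and $v_c=\sqrt{w_c^2-2\Phi}$. With a dot for $d/d\Phi$, define

$$n=\int\frac{\mu w}{v_i}dw,\qquad b=-\dot n=\int\frac{\mu w}{v_i^3}dw,\qquad n_e=n_0e^{-\Phi}\int_{-v_c}^\infty M,\qquad a=-\dot n_e=n_e+\frac{\varepsilon j}{v_c},$$

and $V=\int_0^\Phi(n-n_e)$.

In Sections 2 and 3, the constants $c,C,k>0$ depend only on $\mu$ and on auxiliary parameters that are fixed before $\varepsilon$. We write $\varepsilon^{-o(1)}$ for a quantity bounded by $C_s\varepsilon^{-s}$ for every $s>0$. We fix a compact interval $I\subset(0,\infty)$ containing $\operatorname{supp}\mu$.

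**Proposition 2.1.** *The problem $\Phi''=n-n_e$, $\Phi(0)=0$, $\Phi(L)=\Phi_L$ has a unique increasing solution, and $\Phi'(0)>0$. It gives the stationary solution*

$$f^\infty=\mu\big(\sqrt{v^2-2\Phi}\big)\mathbf 1_{v>\sqrt{2\Phi}},\qquad g^\infty=n_0e^{-\Phi}M(v)\mathbf 1_{v>-v_c},\qquad E^\infty=\Phi'.$$

*If $L\ge\log(1/\varepsilon)$, the following hold.*

a) *$b\le Bn$, $\ n_e\le e^{-\Phi}$ and $\Phi''\ge0$.*

b) *$\Phi'\ge k\Phi$ where $\Phi\le1$, and $\Phi'(0)\le\Phi(1)\le Ce^{-kL/2}$.*

c) *For fixed $\varphi>0$, the set $\{\Phi\ge\varphi\}$ has length $O(\Phi_L^{3/4})$. On it,*
$$\Phi'\asymp\Phi^{1/4},\qquad \Phi'^2=2j\sqrt{2\Phi}+O(1),\qquad \int_x^La\,\Phi^m\le C_me^{-3\Phi(x)/4}.$$

*Proof.* The function $w/v_i$ increases with $w$, so Chebyshev's integral inequality gives $b\le\int\mu(w/v_i)w^{-2}\le Bn$. Hence $n\ge e^{-B\Phi}$, while $n_e\le e^{-\Phi}$. So $V\asymp\Phi^2$ for $\Phi\le1$, and $V=j\sqrt{2\Phi}+O(1)$.

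The equation is equivalent to $\Phi'^2=\Phi'(0)^2+2V$. The condition $L=\int_0^{\Phi_L}(\Phi'(0)^2+2V)^{-1/2}d\Phi$ determines $\Phi'(0)>0$. The estimates follow, using $a\,dx=-dn_e/\Phi'$ for the last one. ∎

## 3. Linear stability

We label trajectories by their velocity $w$ at $x=0$. An electron has velocity $v_e=\operatorname{sgn}(w)\sqrt{w^2-2\Phi}$ on $[0,x_w]$. Here $x_w$ is its turning point if $|w|<w_c$, and $x_w=L$ otherwise. Put

$$\nu=n_0M(w)\mathbf 1_{w>-w_c}\,dw+\frac{\varepsilon j}{w_c}\,\delta_{-w_c}.$$

The atom comes from the jump of $g^\infty$. One has

$$\int w\,d\nu=0,\qquad\int w^2d\nu=1,\qquad\int_{x_w\ge x}\frac w{v_e}\,d\nu=a,\qquad\int_{w>w_c}w\,d\nu=\varepsilon j .$$

We write a perturbation proportional to $e^{pt}$ as $(-\kappa\,\partial_vf^\infty/v,\ h\,\partial_vg^\infty/v,\ E)$, with the convention $h=0$ for $x>x_w$. The linearized equations are the following, with $\theta=1$:

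$$\partial_x\kappa+\frac p{v_i}\kappa=E,\quad\kappa(0,w)=0,\qquad\partial_xh+\frac{\varepsilon p}{v_e}h=E,\quad h(0,w)=0\ \ (w>0), \tag{3.1}$$

$$h(x_w,-w)=h(x_w,w)\ \ (0<w<w_c),\qquad h(L,-w_c)=0, \tag{3.2}$$

$$E'=\rho:=\int\frac w{v_e}h\,d\nu-\theta\int\frac{\mu'\kappa}{v_i}dw, \tag{3.3}$$

$$\mathcal B[E]:=pE(L)-\theta\int\mu'\kappa(L)\,dw+\frac1\varepsilon\int_{w>w_c}wh(L)\,d\nu=0. \tag{3.4}$$

The parameter $\theta\in[0,1]$ serves for a deformation. We call $p$ an eigenvalue if (3.1)–(3.4) has a solution with $E\ne0$.

**Theorem 3.1 (Linear stability).** *Assume (1.4). There is $\varepsilon_0>0$, depending only on $\mu$, such that for all $0<\varepsilon\le\varepsilon_0$ and all $L\ge\log(1/\varepsilon)$ no eigenvalue has $\operatorname{Re}p\ge0$.*

**Remark.**

- The sheath has width $O(\log^{3/4}(1/\varepsilon))$. The condition on $L$ asks only that the slab be somewhat wider than the sheath.
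- Let $\mu$ have support $[r_1,r_2]$ and a single interior critical point. Then (1.4) reduces to $\int\mu\,(w-r_l)^{-2}dw<1$ for $l=1,2$. Every such profile satisfies it after a dilation. Symmetric profiles with $r_1$ small give values of $B$ arbitrarily close to $1$.
- The proof does not give an explicit $\varepsilon_0$, and we do not claim that (1.4) is necessary.

### 3.1. Reduction to the imaginary axis

For a time dependent field $\tilde E$, let $\varrho[\tilde E]$ be the linearized charge density and $\jmath[\tilde E]$ the linearized current at the wall. Both are computed with zero initial data, and their ion parts are multiplied by $\theta$. Define

$$(\mathcal K*\tilde E)(t,x)=\int_0^te^{s-t}\big(\tilde E(s,L)-\jmath[\tilde E](s)\big)ds-\int_x^L\varrho[\tilde E](t,y)\,dy. \tag{3.5}$$

By Duhamel's formula, the last term is built from the kernels

$$y\mapsto\int\mathbf 1\{\text{the particle issued from }(y,v)\text{ is in }(x,L)\text{ after time }s\}\ \partial_vg^\infty(y,dv)$$

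and their analogues for ions. The term with $\jmath$ is built in the same way from the exit times.

The set of $(y,v)$ that are at a given position after time $s$ is null for the finite measures $|\partial_vf^\infty|$ and $|\partial_vg^\infty|$. So these kernels are continuous in $(s,x)$ with values in $L^1(dy)$. Since $\Phi'\ge\Phi'(0)>0$, transit times are bounded. Thus $\mathcal K(s)$ is a norm continuous family of compact operators on $C[0,L]$, of size $O(e^{-s})$.

Its Laplace transform $\hat{\mathcal K}(p)$ is holomorphic for $\operatorname{Re}p>-1$. It tends to zero as $|p|\to\infty$ in $\operatorname{Re}p\ge-1/2$, uniformly in $\theta$. The eigenvalues are the points where $1-\hat{\mathcal K}(p)$ is not invertible.

By the operator Rouché theorem [7], the number of eigenvalues in $\operatorname{Re}p>0$, counted with multiplicity, is independent of $\theta$ provided that none lies on the imaginary axis.

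**Lemma 3.2.** *An eigenfunction satisfies Ampère's law on $[0,L]$:*

$$\varepsilon pE-\varepsilon\theta\int\mu'\kappa\,dw+\int wh\,d\nu=0. \tag{3.6}$$

*If $\theta=0$, then $\operatorname{Re}p\le0$. If $p$ is imaginary, then $p\neq0$ and*

$$\int|w|\,|h(0,w)|^2d\nu\le\varepsilon\int|\mu'|\,|\kappa(L,w)|^2dw. \tag{3.7}$$

*Proof.* By (3.1)–(3.3), the left side of (3.6) is constant. By (3.4) it vanishes at $L$. Multiply (3.6) by $\bar E$, integrate, and use

$$2\operatorname{Re}(\bar Ewh)=w\,\partial_x|h|^2+2\varepsilon\operatorname{Re}p\,\frac w{v_e}|h|^2$$

and its analogue for $\kappa$. The terms at the turning points cancel, and the other electron boundary terms are non negative. This gives the claim for $\theta=0$, and (3.7).

Let $p=0$ and $U=\int_0^xE$. Then (3.4) gives $U(L)=0$, and (3.3) becomes $U''=(a-\theta b)U$. The function $\Phi'$ is a positive supersolution of this equation, so $U=0$. ∎

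By conjugation, it remains to exclude $p=i\omega$ with $\omega>0$, for all $\theta\in[0,1]$. We put $\Omega=\varepsilon\omega$.

### 3.2. An invariant cone

We first replace $h$ by the potential and study the reference system

$$\begin{gathered}J'=aU,\qquad U'=E=J-Q,\qquad Q=\theta\int\mu w\tau\,dw,\\ \partial_x\kappa+\frac{i\omega}{v_i}\kappa=E,\qquad\partial_x\tau+\frac{i\omega}{v_i}\tau=\frac\kappa{v_i^3},\end{gathered} \tag{3.8}$$

with $J=\tau=0$ and $U=\kappa\ne0$ at $x=0$. Since $\partial_w\kappa=i\omega w\tau$, integration by parts gives

$$-\theta\int\mu'\kappa\,dw=i\omega Q,\qquad E'=aU-\theta\int\frac{\mu'\kappa}{v_i}dw. \tag{3.9}$$

**Lemma 3.3.** *Fix $\Phi_*$ and let $\varepsilon$ be small. For all $\omega\ge0$, on $\{0<\Phi\le\Phi_*\}$ the function $|J|^2/(\Phi a)$ is positive and non decreasing, and $|Q|^2\le|J|^2/a$.*

*Proof.* Let $d\pi=\theta\mu w^{-2}dw$. On $\mathbb C\oplus L^2(\pi)$ consider the form $\langle\xi,y\rangle=\bar\xi_0y_0-\int\bar\xi y\,d\pi$. The index $0$ marks the scalar component.

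Put $\ell=-\dot a/a$, which equals $1+O(\varepsilon)$ in $C^1[0,\Phi_*]$. Set

$$\beta_0=a,\quad\beta=(w/v_i)^3,\qquad\sigma_0=1-\ell\Phi,\quad\sigma=\sigma_0+d,\quad d=\Phi\,(\ell-3v_i^{-2})_+ .$$

For each component define

$$G=\int_0^\Phi\beta\sigma\,d\Phi,\qquad S=\tfrac12\Phi'\sigma,\qquad\mathsf M=\beta/G,\qquad\mathsf N=S^2\mathsf M-S'.$$

Let $\xi=G^{-1/2}(J,w^3\tau)$, $\ y=G^{1/2}(U,\kappa)-S\xi$ and $\mathbf e=G^{1/2}$. Let $\mathsf R$ be multiplication by $(0,i\omega/v_i)$. Then (3.8) becomes

$$\xi'+\mathsf R\xi=\mathsf My,\qquad y'+\mathsf Ry=\langle\mathbf e,\xi\rangle\mathbf e+\mathsf N\xi .$$

*Step 1: The coefficients.* We claim that

$$0<\mathsf M\le\mathsf M_0,\qquad\mathsf N\le\mathsf N_0,\qquad\mathsf N+\mathsf N_0+\langle\mathbf e,\mathbf e\rangle\ge0. \tag{3.10}$$

We have $G_0=\Phi a$. Since $1-3\Phi v_i^{-2}\le\sigma\le1$, we have $\Phi\beta\le G\le\Phi$. Hence $\mathsf M\le1/\Phi=\mathsf M_0$.

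Next, $d/\Phi$ is non decreasing and $\sigma+\sigma_0\le2$. So

$$\mathsf N_0-\mathsf N\ge\tfrac12\big(\Phi''d+\Phi'^2\dot d\big)-\frac{\Phi'^2(\sigma^2-\sigma_0^2)}{4\Phi}\ge\frac{\Phi'^2}2\Big(\dot d-\frac d\Phi\Big)\ge0 .$$

For the last inequality in (3.10), we first compute with $a=e^{-\Phi}$. Then $d\le\Phi$, $\dot d\le1$, $\Phi''=\dot V$ and $\ddot V=a-b$. Therefore

$$\mathsf N+\mathsf N_0\ge\Phi'^2\Big(\frac{(1-\Phi)^2}{4\Phi}+\frac12\Big)-\sigma_0\dot V-\frac{\Phi\dot V}2,\qquad\langle\mathbf e,\mathbf e\rangle\ge\sigma_0\dot V+V-Z,$$

where $Z=\int_0^\Phi\!\int\mu wv_i^{-3}d\,dw\,d\Phi$. Since $wv_i^{-3}(1-3v_i^{-2})\le1/12$ and $\Phi wv_i^{-3}\le3^{-3/2}$, we have $Z\le\min(\Phi^2/24,\Phi/5)$. With $\Phi'^2\ge2V$, the sum of the two lower bounds is at least

$$\frac{\mathcal G-2\Phi Z}{2\Phi},\qquad\mathcal G=(1+\Phi)^2V-\Phi^2\dot V .$$

This is equivalent to $(1-B)\Phi/4$ at $0$, and Step 2 shows that it is positive for $\Phi>0$. Restoring the true $a$ changes the bound by $O(\varepsilon\Phi)$. This proves (3.10).

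*Step 2: An elementary inequality.* With $s=v_i/w$, the ion part of $\mathcal G$ is

$$\Phi\int\mu\Big(\frac{2(1+\Phi)^2}{1+s}-\frac\Phi s\Big)dw .$$

The integrand is a non negative combination of $\frac1{1+s}$ and $\frac6{1+s}-\frac1s$. Both are decreasing and convex in $s^2=1+2\Phi/w^2$ on $[1,\infty)$. By Jensen's inequality and $B<1$, it suffices to treat $\mu=\delta_1$.

Write $\Phi=u+u^2/2$. Then $V=u-1+e^{-\Phi}$, and $\dot V=\phi/(1+u)$ with $\phi=dV/du=1-(1+u)e^{-\Phi}$.

If $u\ge2$, then $\mathcal G\ge\Phi^2(u-1-\frac1{1+u})\ge\frac23\Phi^2>2\Phi Z$.

Let $0<u\le2$. The function $\phi'(u)/u=(2+u)e^{-\Phi}$ decreases, so $V\ge u\phi/3$. Moreover

$$e^\Phi\ge1+u+u^2+\tfrac23u^3+\tfrac5{12}u^4\ge(1+u)(1+\tfrac45u^2),$$

so $\phi\ge4u^2/(5+4u^2)$. Using $\Phi^2/(1+u)\le u^2+u^4/4$, we get

$$\mathcal G\ge\frac{4u^3}{3(5+4u^2)}\Big(1-u+2u^2+\frac{u^3}4+\frac{u^4}4\Big).$$

The right side exceeds $\Phi^3/12$ if and only if

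$$11-\tfrac{47}2u+\tfrac{97}4u^2-\tfrac{21}8u^3+u^4-\tfrac12u^5>0 .$$

For $u\le2$ this polynomial is at least $11-\frac{47}2u+19u^2$, which is positive.

*Step 3: Invariance.* As $x\to0$, the vectors $\xi$ and $y$ are to leading order positive multiples of $U(0)(\sqrt{a(0)},1)$, of size $\sqrt x$. Since $a(0)>\theta B$, the numbers $\langle\xi,\xi\rangle$, $\langle y,y\rangle$ and $\operatorname{Re}\Lambda$ are positive for small $x$, where $\Lambda=\langle\xi,y\rangle$. The derivative of $\Lambda$ is real, so $\Lambda$ is real.

As long as $\langle\xi,\xi\rangle$ and $\langle y,y\rangle$ are positive, we have $|\xi_0y_0|>\int|\xi y|\,d\pi$, so $\Lambda>0$. Since $\operatorname{Im}\bar\xi_0y_0=\int\operatorname{Im}\bar\xi y\,d\pi$, it follows that

$$\operatorname{Re}\bar\xi_0y_0\ge\int|\operatorname{Re}\bar\xi y|\,d\pi. \tag{3.11}$$

Hence $\langle\xi,\xi\rangle$ and $|\xi_0|^2$ are non decreasing.

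The form has exactly one positive direction. So the Gram determinant of $(\xi,y,\mathbf e)$ is non negative, and $|\langle\mathbf e,\xi\rangle|^2\ge\langle\mathbf e,\mathbf e\rangle\langle\xi,\xi\rangle$. Expanding the determinant gives

$$2\operatorname{Re}\big(\langle y,\mathbf e\rangle\langle\mathbf e,\xi\rangle\big)\ge\langle\mathbf e,\mathbf e\rangle\Lambda .$$

Therefore $\langle y,y\rangle'\ge\operatorname{Re}\big\langle y,(2\mathsf N+\langle\mathbf e,\mathbf e\rangle)\xi\big\rangle\ge0$, by (3.10) and (3.11). So both squares stay positive.

Finally $|\xi_0|^2=|J|^2/(\Phi a)$, and $|Q|^2\le\Phi\int|\xi|^2d\pi\le\Phi|\xi_0|^2$. ∎

### 3.3. The response of the wall potential

**Proposition 3.4.** *For small $\varepsilon$ and all $\omega>0$, the solution of (3.8) has $J(L)\ne0$. If it is normalized by $J(L)=1$, then*

$$|E|\le C\Phi^{1/2},\qquad|U-U(0)|\le C(\Phi^{1/2}+\Phi),\qquad|U(0)|\le Ce^{-kL/4}, \tag{3.12}$$

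$$|i\omega+jU(L)|\ge c\,(1+\omega)/\Phi_L. \tag{3.13}$$

*Proof.* Fix a small level $\varphi>0$ such that $a-b\ge c$ where $\Phi\le\varphi$. Let $\Phi(x_0)=\varphi$. For $x\ge x_0$ put $u=\sqrt{2\Phi}$, $\ t(x)=\int_{x_0}^xdy/u$ and $T=t(L)$. Then $1+t\asymp\Phi^{1/4}$, $\ L-x_0\asymp T^3$, and $T\to\infty$ as $\varepsilon\to0$.

*Step 1: Bounds.* Normalize first by $|J(x_0)|=1$. On $[0,x_0]$, Lemma 3.3 gives $|J|+|Q|\le C\Phi^{1/2}$, hence $|U-U(0)|\le C\Phi^{1/2}$. From $J(1)=\int_0^1aU$ we get $|U(0)|\le C\Phi(1)^{1/2}$. So $U,\kappa,\tau$ are $O(\Phi(\max(x,1))^{1/2})$ there.

The functions $K=|U(0)|+\int_0^x|E|$ and $A=\int\mu w|\tau|\,dw+\int_0^xaK$ satisfy $K'\le A$ and $A'\le(a+b)K$. For large $u$ we have $b\le ju^{-3}$ and $u'\ge0.95\,(2j/u)^{1/2}$. So

$$(A,K)=\Big(u^{1/3},\ \tfrac35(2j)^{-1/2}u^{11/6}\Big)$$

is a supersolution when $a$ is omitted. The term with $a$ is absorbed by the bounded factor $\exp(C\int au^{3/2})$. Thus, on $[x_0,L]$,

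$$|E|+|\tau|\le C\Phi^{1/6},\qquad|U|+|\kappa|\le C\Phi^{11/12},\qquad|J(L)-J|\le Ce^{-3\Phi/4}. \tag{3.14}$$

These constants do not depend on $\Phi_*$. At the level $\Phi_*$, Lemma 3.3 gives $|J|\ge c\,\Phi_*^{1/2}e^{-\Phi_*/2}$. Choosing $\Phi_*$ large, we get $|J(L)|\asymp1$. This proves (3.12), and from now on $J(L)=1$.

Since $|U(L)|\le C\Phi_L$, it remains to show that $|i\omega+jU(L)|\ge c$.

*Step 2: $\omega\ge\omega_0$, for any fixed $\omega_0>0$.* Write $i\omega\tau=\kappa v_i^{-2}-v_i\partial_x\tau$ and integrate by parts. By (3.14), $\omega\,|\int_{x_0}^LQ|\le CT^{8/3}$. So $U(L)=L-x_0+o(T^3)$, which has a large positive real part.

*Step 3: The static solution.* Let a superscript $s$ denote the solution for $\omega=0$, with $J^s(L)=1$. Then $\kappa^s=U^s$, and

$$(E^s\Phi'-U^s\Phi'')'=(1-\theta)\,b\,U^s\Phi'.$$

The bracket vanishes at $0$. So $U^s>0$, $E^s\ge0$, and $U^s/\Phi'$ is non decreasing. Consequently

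$$0\le Q^s\le J^s\le1,\qquad U^s\ge\Phi'J^s,\qquad n_eQ^s\le\theta nJ^s .$$

The second inequality uses $\int a\Phi'\le1$. The third uses $b/a\le n/n_e$ and the fact that $n/n_e$ increases. In particular $U^s\ge c$ on $[x_0,L]$.

Let $\omega\le1$. By Step 1, $U''-(a-\theta b)U$ is $O(\omega)$ in $L^1(0,x_0)$. Choose $\gamma=O(1)$ so that $\tilde U=U-\gamma U^s$ vanishes at $x_0$. Since $\tilde U'(0)=0$ and $a-\theta b\ge c$, the maximum principle gives $\|\tilde U\|_{L^1(0,x_0)}\le C\omega$.

So all the unknowns differ at $x_0$ from $\gamma$ times their static values by $O(\omega)$. By Grönwall's lemma, the difference is $O(\omega e^{C\Phi^{3/4}})$ on $[x_0,L]$. Comparing the values of $J(L)$ gives $\gamma=1+O(\omega)$. We may therefore take $\gamma=1$, and

$$|J-J^s|+n_e|Q-Q^s|\le C\omega e^{-\Phi/2}\quad\text{on }[x_0,L]. \tag{3.15}$$

*Step 4: A positive kernel.* Let $\mathsf D=\partial_x+i\omega/u$. Define $\kappa_*$ by $\mathsf D\kappa_*=E$ and $\kappa_*(x_0)=U(x_0)$. Since $|1/u-1/v_i|\le C\Phi^{-3/2}$, (3.14) gives $|\kappa-\kappa_*|\le C\omega\Phi^{1/6}$, and then

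$$\mathsf DQ=\theta b\kappa_*+e_1,\qquad|e_1|\le C\omega\Phi^{-4/3}. \tag{3.16}$$

With $\Pi=\Phi'Q+\theta n\kappa_*$, we obtain

$$\mathsf DQ=\frac bn(\Pi-\Phi'Q)+e_1,\qquad\mathsf D\Pi=(1-\theta)nQ+(\theta nJ-n_eQ)+\Phi'e_1 .$$

We regard $\theta nJ-n_eQ$ as a source. For $\omega=0$, the homogeneous system has a non negative propagator. Its first row is bounded, because $(1,\Phi')\exp(\int n_e/\Phi')$ is a supersolution. For $\omega>0$ the propagator is multiplied by $e^{-i\omega(t(x)-t(y))}$.

The static data and sources are non negative. By (3.15) and (3.16), the true ones differ from them by $O(\omega)$, measured in $L^1$ for the sources. Hence

$$Q(x)=\int e^{-i\omega(t(x)-t(y))}\,\Gamma_x(dy)+O(\omega), \tag{3.17}$$

where $\Gamma_x$ is a positive measure on $[x_0,x]$ of mass $Q^s(x)$. The homogeneous static equation gives $(Q/n)'=b\Pi/n^2\ge0$. So $\Gamma_x([x_0,y])\ge Q^s(y)\,n(x)/n(y)$ for $y\le x$.

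*Step 5: $\omega T\le1$.* Take $y$ with $t(y)=T/2$. Use (3.17) and the inequality $1-\cos s+\sin s\ge s/2$ on $[0,1]$. This gives

$$(\operatorname{Re}+\operatorname{Im})\,U(L)\ge U^s(L)+c\,\omega T^4Q^s(y)-C\omega T^3 .$$

If $Q^s(y)\le1/2$, then $U^s(L)\ge\int_{x_0}^y(J^s-Q^s)\ge cT^3$, because $Q^s$ increases. In both cases the right side is at least $U^s(L)/2\ge c$.

*Step 6: $1/T\le\omega\le\omega_0$.* Put $\delta=T^{-3}\int_{x_0}^L|1-Q|$, so that $|\kappa_*|\le C+\delta T^3$. Test (3.16) against $\chi(t/T)$, where $\chi\ge0$ is a bump function supported in $(1/2,1)$. We find

$$\omega T\Big(\int\chi-C\delta\Big)\le C(\delta+T^{-3}+\omega),$$

hence $\delta\ge c$. By (3.17), $|Q|\le1+C\omega$, so $2\operatorname{Re}(1-Q)\ge|1-Q|^2-C\omega$. Thus $\operatorname{Re}U(L)\ge cT^3-C\omega T^3-C$. This is large if $\omega_0$ is small. ∎

### 3.4. Estimates in the plasma core

We return to kinetic electrons. A *triple* $(E,h^0,F)$ consists of a field $E$, a datum $h^0\in L^2(\nu)$ vanishing for $w>0$, and a source $F\in L^1(0,L)$, such that $E'=\rho+F$. Here $\kappa$ and $h$ solve (3.1) with $h(0)=h^0$. We do not impose (3.2) or (3.4). An eigenfunction gives a triple with $F=0$.

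Let $\kappa^\flat,h^\flat$ solve the same transport problems with $v_i,v_e$ replaced by $w$. Define $r$ by

$$E'=\int h^\flat d\nu-\theta\int\frac{\mu'\kappa^\flat}w\,dw+r+F .$$

Norms of $\kappa$ are taken in $L^2(I)$ and norms of $h$ in $L^2(\nu)$. Put

$$\mathcal Y=|E|+(1+\omega)\|\kappa^\flat\|+\|h^\flat\|.$$

For a small $\delta_0\in(0,1)$, define $X$ by $(1+\Omega)\Phi(X)=\delta_0/16$. Let $\psi(x)=\delta_0e^{-k(X-x)}$, so that $(1+\Omega)\Phi\le\psi/16$ on $[0,X]$. With $\alpha=1/100$, set

$$N=\mathcal Y(0)+\sup_{[0,X]}\psi^\alpha\mathcal Y,\qquad N'=N+\|F\|_{L^1}.$$

**Lemma 3.5.** *For $x\le X$, with $C$ independent of $\delta_0$,*

$$\int_0^x|r|\le C\psi^{1/10}N,\qquad\|\kappa\|+\|h\|_{L^1(\nu)}+\|h\mathbf 1_{|w|>1/2}\|\le C\psi^{-\alpha}N .$$

*Proof.* For the ions, Duhamel's formula gives $\|\kappa-\kappa^\flat\|\le C\omega\int_0^x\Phi\|\kappa^\flat\|\le C\psi^{1-\alpha}N$, which suffices.

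For the electrons, let $\eta=2^{-l}$. Put $A_0=\{|w|>1/2\}$, and $A_l=\{\eta/2<|w|\le\eta\}$ for $l\ge1$. Let $y_l$ be the largest point of $[0,X]$ where $\psi\le\eta^4$, or $0$ if there is none. Then $X-y_l\le Cl$.

For $x<y_l$ and $w\in A_l$, we have $|w/v_e-1|+\Omega|1/v_e-1/w|\le C\psi\eta^{-3}$. Duhamel's formula gives

$$\|h-h^\flat\|_{A_l}+\|(w/v_e-1)h\|_{A_l}\le C\eta^{-3}\psi^{1-\alpha}N. \tag{3.18}$$

If $y_l<X$, we continue with the fact that $|h|$ and $|h^\flat|$ vary at rate at most $|E|$. This gives

$$\Big\|\sup_{[y_l,X]}(|h|+|h^\flat|)\Big\|_{A_l}\le C\eta^{-4\alpha}N .$$

Also $\int_{y_l}^{\min(X,x_w)}(w/v_e)\,dx\le Cl$, because $\Phi'\ge k\Phi$. Since $\nu(A_l)\le C\eta$, the set $A_l$ contributes to $\int_0^x|r|$ at most

$$CN\Big(\eta^{-5/2}\min(\psi,\eta^4)^{1-\alpha}+l\,\eta^{1/2-4\alpha}\mathbf 1_{\eta^4<\psi}\Big).$$

Summing over $l$ proves the first claim. The second follows from the same bounds. ∎

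**Lemma 3.6.** *Suppose that $\Omega\le1$, or that the triple is an eigenfunction. Then*

$$\sup_{[X,L]}|E|\le\mathcal AN',\qquad\int_X^L|E|\le\varepsilon^{-o(1)}N',$$

*where $\mathcal A=C$ if $\omega\ge\varepsilon^{-1/2}$, and $\mathcal A=\varepsilon^{-o(1)}$ otherwise. The constants depend on $\delta_0$.*

*Proof.* Let $W=\int_X^x|E|$. Then $|h|\le|h(X)|+W$ and $\|\kappa\|\le C(N+W)$.

Let $\Omega\le1$. Then $L-X\le C\Phi_L^{3/4}$ and $\int_X^{x_w}(w/v_e)\,dx\le C(1+w^2)$. Integrate $E'=\rho+F$. For the ion term we may also use $i\omega\kappa/v_i=E-\partial_x\kappa$. We get

$$|E(x)|\le CN'+\int_X^xaW+C\min\Big\{\int_X^x(N+W),\ \frac{N+W}\omega\Big\}.$$

We have $\int_X^L(1+x-X)\,a\,dx\le C$. Grönwall's lemma gives $\mathcal A=Ce^{C(L-X)}$ in general, and $\mathcal A=C$ when $\omega\ge\varepsilon^{-1/2}$.

If $\Omega>1$, (3.6) gives $\Omega|E|\le C(e^{-\Phi/3}+\varepsilon)(N+W)$. Moreover $\int_X^L(e^{-\Phi/3}+\varepsilon)\le C\log(1+\Omega)$. So $W+|E|\le CN$. ∎

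We now introduce the van Kampen amplitudes. Let $P(\zeta)=\int\mu'(w)(w-\zeta)^{-1}dw$. By (1.4), the closure of the set of its boundary values avoids $[1,\infty)$. Hence

$$|1+s^2-\theta P(\zeta\pm i0)|\ge c\,(1+s^2)\qquad(\zeta,s\in\mathbb R). \tag{3.19}$$

For non real $z$ put $q=-i\Omega/z$ and

$$\mathcal S_z=qE+\int\frac{wh^\flat}{w-z}d\nu-\theta\int\frac{\mu'\kappa^\flat}{w-z/\varepsilon}dw,\qquad D(z)=-q^2+\int\frac{w\,d\nu}{w-z}-\theta P(z/\varepsilon).$$

Differentiation gives

$$\mathcal S_z'=q\mathcal S_z+D(z)E+q(r+F). \tag{3.20}$$

The electron term of $\mathcal S_z$ equals $\int h^\flat d\nu+z\mathcal H(z)$, where $\mathcal H$ is the Cauchy transform of $h^\flat\nu$. The boundary values of $\mathcal H$ have norm at most $C\|h^\flat\|$ in $L^2(-1,\infty)$. Integrating (3.20) and taking boundary values from either side, we obtain for almost every real $z$

$$D(z)\,h_\circ^\flat(x,z)=\mathcal S_z(x)-e^{qx}\mathcal S_z(0)-q\int_0^xe^{q(x-y)}(r+F)\,dy. \tag{3.21}$$

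Here $h_\circ^\flat(x,z)=\int_0^xe^{q(x-y)}E\,dy$ is the flat solution with zero datum. Note that $h_\circ^\flat(x,\varepsilon w)=\kappa^\flat(x,w)$.

Similarly, the momentum flux

$$H=\|h^\flat\|^2-\theta\int\frac{\mu'}w|\kappa^\flat|^2dw-|E|^2\qquad\text{satisfies}\qquad H'=-2\operatorname{Re}\bar E(r+F). \tag{3.22}$$

**Lemma 3.7.** *For small $\varepsilon$, an eigenfunction satisfies $\|h^0\|\le\varepsilon^{1/5}N$.*

*Proof.* By (3.7) and Lemma 3.6, the velocities $|w|\ge\varepsilon^{1/2}/2$ contribute at most $\varepsilon^{1/2-o(1)}N^2$ to $\|h^0\|^2$.

Consider $A_l$ with $\eta\le\varepsilon^{1/2}$. There $\int w(w-z)^{-1}d\nu=1+O(\varepsilon+|z|)$, so $|D|\ge c(1+|q|^2)$ by (3.19).

The ion term of $\mathcal S_z$ has norm at most $C\eta^{1/2}\|\kappa^\flat\|$ on $A_l$. Indeed, it is pointwise bounded if $\eta\le c\varepsilon$, and its norm in $L^2(\mathbb R)$ is at most $C\varepsilon^{1/2}\|\kappa^\flat\|$. So (3.21) gives $\|h_\circ^\flat\|_{A_l}\le C\eta^{1/2}\psi^{-\alpha}N$.

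Let $h_\circ$ solve the true transport equation with zero datum. As in (3.18), $\|h_\circ(y_l)\|_{A_l}\le C\eta^{1/2-4\alpha}N$. Furthermore $\int_{y_l}^L|E|\le(Cl\eta^{-4\alpha}+\varepsilon^{-o(1)})N$. By (3.2), for $w>0$,

$$|h^0(-w)|\le|h_\circ(x_w,w)|+|h_\circ(x_w,-w)| .$$

Summing over $l$, these velocities contribute at most $\varepsilon^{1/2-4\alpha-o(1)}N^2$. ∎

### 3.5. Frequencies below the electron plasma frequency

For $\zeta=z/\varepsilon$ and $q=-i\omega/\zeta$, put

$$D^*=1-q^2-\theta P(\zeta),\qquad\mathcal S^*=qE+\int h^\flat d\nu-\theta\int\frac{\mu'\kappa^\flat}{w-\zeta}dw .$$

By (3.19), $\zeta^2D^*$ has no real zero. Deforming $\theta$ to $0$, we see that $D^*$ has exactly one zero $q_+$ in $\operatorname{Re}q>0$ and one zero $q_-$ in $\operatorname{Re}q<0$. Both are simple.

They tend to $\pm\sqrt{1-\theta B}$ as $\omega\to0$ and to $\pm1$ as $\omega\to\infty$. So $|q_\pm|$, $|\operatorname{Re}q_\pm|$ and $|\partial_qD^*(q_\pm)|$ are comparable to $1$, uniformly in $\omega$ and $\theta$. Let $s_\pm(x)$ be the value of $\mathcal S^*$ at $q_\pm$. Then $|s_\pm|\le C(|E|+\|h^\flat\|+\|\kappa^\flat\|)$.

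**Lemma 3.8.** *If $\delta_0$, $\Omega$ and $\varepsilon$ are small, every triple satisfies*

$$N\le C\big(|s_+(X)|+\|h^0\|+\|F\|_{L^1}\big).$$

*Proof.* Let $\bar{\mathcal Y}=\sup_{[0,X]}\mathcal Y$ and

$$\mathsf m=|s_+(X)|+\|h^0\|+\|r+F\|_{L^1(0,X)}+(\varepsilon+\Omega)^{1/2}\bar{\mathcal Y}.$$

At the points $z$ corresponding to $q_\pm$, we have $|\operatorname{Im}z|\asymp|z|\asymp\Omega$. Hence $|z\mathcal H(z)|\le C\Omega^{1/2}\|h^\flat\|$ and $|D(z)|\le C(\varepsilon+\Omega^{1/2})$.

Integrate (3.20) backward for $q_+$. This gives $|s_+|\le C\mathsf m$. Since $s_\pm(0)=q_\pm E(0)+\int h^0d\nu$, we get $|E(0)|+|s_-(0)|\le C\mathsf m$. Forward integration for $q_-$ then gives $|s_-|\le C\mathsf m$.

Fix $x$, and consider $\mathcal F=\mathcal S^*/D^*$ as a function of $\zeta$. On $I$ we have $|D-D^*|\le C\varepsilon$ and $\|\mathcal S-\mathcal S^*\|_{L^2(I)}\le C\varepsilon^{1/2}\|h^\flat\|$. So (3.19) and (3.21) show that both boundary values of $\mathcal F$ satisfy

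$$\|\mathcal F_\pm-\kappa^\flat\|_{L^2(I)}\le C\mathsf m/(1+\omega).$$

The jump of $\mathcal F$ across $I$ obeys the same bound. Let $\mathcal C$ be the Cauchy integral of this jump.

Outside $I$, the function $\mathcal F$ is meromorphic with two poles. It is bounded at infinity and vanishes at $\zeta=0$. By Liouville's theorem,

$$\mathcal F=\sum_\pm\frac{s_\pm}{\partial_qD^*(q_\pm)\,(q-q_\pm)}+\mathcal C(\zeta)-\mathcal C(0).$$

On $I$ we have $|q-q_\pm|\ge c(1+\omega)$, so $(1+\omega)\|\kappa^\flat\|\le C\mathsf m$. The derivative of $\mathcal F$ at $\zeta=0$ is $E/(i\omega)$, so $|E|\le C\mathsf m$. Then (3.22) gives $\|h^\flat\|\le C\mathsf m$.

Thus $\bar{\mathcal Y}\le C\mathsf m$, with $C$ independent of $\delta_0$. By Lemma 3.5, $\|r\|_{L^1(0,X)}\le C\delta_0^{1/10}\bar{\mathcal Y}$. The two terms containing $\bar{\mathcal Y}$ can be absorbed. ∎

**Lemma 3.9.** *If $\Omega\le1/2$, every triple satisfies $|\mathcal B[E]|\le(\omega\mathcal A+\varepsilon^{-o(1)})N'$.*

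*Proof.* Lemma 3.6 bounds the first two terms of (3.4). For $z\ge w_c$, the moments of $\nu$ give

$$\int\frac{w\,d\nu}{w-z}=-\frac1{z^2}+\frac1{z^2}\int\frac{w^3d\nu}{w-z}=-\frac{1+o(1)}{z^2}.$$

Also $P(z/\varepsilon)=O(\varepsilon^2/z^2)$. Hence $|D|\ge1/(2z^2)$, and (3.21) yields

$$\|w^{-3}h^\flat\|_{L^2((w_c,\infty),dw)}\le C\psi^{-\alpha}N'.$$

By Duhamel's formula, $h(X)$ obeys the same bound. The last term of (3.4) is therefore at most

$$C\varepsilon^{-1}\|w^4M\|_{L^2(w_c,\infty)}N'+j\int_X^L|E|\le\varepsilon^{-o(1)}N'.\qquad∎$$

**Proposition 3.10.** *There is $\Omega_0>0$ such that, for small $\varepsilon$, no eigenvalue $i\omega$ has $0<\Omega\le\Omega_0$.*

*Proof.* Let $E^*$ and $U^*$ be the field and potential of Proposition 3.4. They define a triple $(E^*,0,F^*)$. The function $\kappa$ of this triple differs from that of (3.8) by $|U^*(0)|$ in modulus. With $U_1=U^*-U^*(0)$, we also have

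$$|h-U_1|\le\Omega\int_0^x|U_1|/|v_e| .$$

By (3.12) and Proposition 2.1,

$$\int_0^{x_w}\frac w{v_e}\int_0^x\frac{|U_1|}{|v_e|}\,dy\,dx\le C(1+|w|)^C .$$

For $|w|\le1$ this follows from $\int_0^x\Phi^{1/2}|v_e|^{-1}dy\le C\Phi(x)^{1/2}/|w|$.

Put $\delta=\min(k/8,1/5)$ and $\vartheta=\Omega+\varepsilon^\delta$. By (3.9),

$$\|F^*\|_{L^1}\le C\Omega+CL|U^*(0)|\le C\vartheta,\qquad\mathcal B[E^*]=i\omega+jU^*(L)+O(\varepsilon^{-o(1)}\vartheta).$$

Lemma 3.8 and (3.12) show that this triple has $N\le C$.

Let $E$ be an eigenfunction. Choose $(\gamma,\gamma^*)\ne0$ so that the triple with field $Z=\gamma E-\gamma^*E^*$ has $s_+(X)=0$. By Lemmas 3.7 and 3.8,

$$N[Z]\le C\varepsilon^{1/5}\big(N[Z]+C|\gamma^*|\big)+C\vartheta|\gamma^*|,$$

so $N'[Z]\le C\vartheta|\gamma^*|$. If $\gamma^*=0$, Lemma 3.6 gives $E=0$, which is excluded. Otherwise we use $\mathcal B[E]=0$ and Lemma 3.9 to get

$$|i\omega+jU^*(L)|\le C(\omega\mathcal A+\varepsilon^{-o(1)})\vartheta .$$

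If $\omega<\varepsilon^{-1/2}$, the right side is at most $(1+\omega)\varepsilon^{\delta-o(1)}$. This contradicts (3.13). If $\omega\ge\varepsilon^{-1/2}$, the left side is at least $\omega/2$ and the right side is at most $C\omega\vartheta$. This is a contradiction for small $\Omega_0$. ∎

### 3.6. Electron frequencies

In the next lemma, $\Phi$ is the limiting profile on $\mathbb R$. It is increasing and solves $\Phi'^2=2V(\Phi)$ with $n_e=e^{-\Phi}$. Thus $\Phi'\asymp\Phi$ near $-\infty$, and $\Phi'\asymp\Phi^{1/4}$ near $+\infty$.

**Lemma 3.11.** *Let $\Omega>0$. Let $E$ be bounded and continuous on $\mathbb R$, with $|E-E_\infty|\le Ce^{cx}$ for a constant $E_\infty$. Let $h$ be the solution of $\partial_xh+i\Omega h/v_e=E$ that tends to $-iwE_\infty/\Omega$ at $-\infty$. Suppose that $h(x_w,w)=h(x_w,-w)$ for all $w>0$, and that $i\Omega E=-\int whM\,dw$. Then $E=0$.*

*Proof.* We regard $h$ as a function of $x$ and of the local velocity $v$. Put $\mathcal E=v^2/2+\Phi(x)$. For $y\le x$ let $v(y)=v\sqrt{1+2(\Phi(x)-\Phi(y))/v^2}$. Then

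$$h(x,v)=-\frac{ivE_\infty}\Omega+\int_{-\infty}^xe^{-i\Omega\int_y^xdy'/v(y')}\Big(E-E_\infty-\frac{i\Phi'E_\infty}{\Omega\,v(y)}\Big)dy .$$

*Step 1: Continuation in $v$.* Off the segment $|v|^2\le2\Phi(x)$ of the imaginary axis, $v(y)$ is holomorphic in $v$. The integral converges and is bounded for $\operatorname{Im}v\ge0$. It also converges for $|\mathcal E|>\mathcal E_0$, if $\mathcal E_0$ is large.

Consider a point of the segment with $\mathcal E=w^2/2>0$. The two boundary values of $h$ solve the same differential equation on $(x_w,x)$. Their initial values are $h(x_w,\pm w)$, so they agree.

Fix $x_1$ with $\Phi(x_1)>4\mathcal E_0$. By Morera's theorem, for $x\ge x_1$ the function $h(x,\cdot)$ is holomorphic outside the oval $\{\operatorname{Im}v<0,\ |\mathcal E|\le\mathcal E_0\}$. The point $v=i\sqrt{2\Phi(x)}$ is a removable singularity.

Expand $h=-ivE_\infty/\Omega+h_0+h_1/v+\cdots$ at infinity. The equation $v\partial_xh-\Phi'\partial_vh+i\Omega h=vE$ gives

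$$h_0'=E-E_\infty,\qquad h_1'=-i\Omega h_0-i\Phi'E_\infty/\Omega. \tag{3.23}$$

So $h_1$ has at most polynomial growth as $x\to+\infty$.

*Step 2: The oval is removable.* Near the oval, $v=-i\sqrt{2(\Phi-\mathcal E)}$. Solving the transport equation from $x_1$, we find that $h$ equals $A(\mathcal E)e^{\Omega\tau(x,\mathcal E)}$ plus a function holomorphic in $|\mathcal E|<3\mathcal E_0$. Here $A$ is the value of $h$ at $x_1$, and $\tau=\int_{x_1}^x(2(\Phi-\mathcal E))^{-1/2}$.

By Cauchy's formula, $h_1$ is a non zero constant times the derivative of

$$\mathcal I(x)=\oint_{|\mathcal E|=2\mathcal E_0}Ae^{\Omega\tau}d\mathcal E .$$

So $\mathcal I$ has at most polynomial growth. Write $\tau=\tau(x,0)+\delta(x_1,\mathcal E)-\delta(x,\mathcal E)$, where

$$\delta(x,\mathcal E)=\int_x^\infty\Big((2(\Phi-\mathcal E))^{-1/2}-(2\Phi)^{-1/2}\Big),\qquad\delta_1(x)=\int_x^\infty(2\Phi)^{-3/2}\asymp\Phi^{-3/4}.$$

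As $x\to\infty$ we have $\delta_1\Phi\to\infty$, so $\delta(x,\zeta/\delta_1)\to\zeta$ locally uniformly in $\zeta$.

Suppose that $m\ge0$ is the first index for which $a_m=\oint Ae^{\Omega\delta(x_1,\cdot)}\mathcal E^md\mathcal E$ is not zero. Cauchy's estimates then give

$$\mathcal I\sim a_m\,\frac{(-\Omega\delta_1)^m}{m!}\,e^{\Omega\tau(x,0)} .$$

Since $\tau(x,0)\asymp x^{1/3}$, this contradicts polynomial growth. So all $a_m$ vanish, and $A$ extends holomorphically to the disc.

*Step 3: Conclusion.* For $x\ge x_1$, the function $h(x,\cdot)$ now extends to an entire function. So $h=-ivE_\infty/\Omega+h_0$ and $h_1=0$. Then (3.23) gives $E=E_\infty(1-\Phi''/\Omega^2)$, which tends to $E_\infty$ at $+\infty$. Ampère's law gives $E=E_\infty e^{-\Phi}/\Omega^2$. Hence $E_\infty=0$, and $E=h=0$ for $x\ge x_1$.

For $x<x_1$ and $\operatorname{Im}w>0$, take $v(y)=\sqrt{w^2-2\Phi(y)}$ in the upper half plane. Then

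$$h=-\int_x^{x_1}e^{i\Omega\int_x^ydy'/v(y')}E\,dy .$$

Let $w$ become real. For $x$ in a compact set, $\int_x^{x_1}dy/|v(y)|$ is bounded uniformly in $w$. So Ampère's law gives $|E(x)|\le C\int_x^{x_1}|E|$, and $E=0$. ∎

**Proposition 3.12.** *For small $\varepsilon$, no eigenvalue $i\omega$ has $\Omega\ge\Omega_0$.*

*Proof.* Otherwise there is a sequence of eigenfunctions with $\varepsilon\to0$ and $N=1$. Then $\omega\to\infty$. Lemma 3.7 and (3.6) give $\mathcal Y(0)\to0$.

*Step 1: The ions are negligible.* Put $\mathcal Y_e=|E|+\|h^\flat\|$. On $\varepsilon I$ we have $|D|\ge c\omega^2$, so (3.21) gives

$$\omega\|\kappa^\flat\|\le C\Big(\mathcal Y_e+\int_0^x|r|\Big)+o(1).$$

Since $\delta_0$ is small, it follows that $\sup\psi^\alpha\mathcal Y_e\ge c$. It also follows that $\|\kappa^\flat\|=o(1)(1+\mathcal Y_e)$. By (3.22) and Lemma 3.5, we then have

$$\sup_{[0,X]}\psi^\alpha|E|\ge c. \tag{3.24}$$

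On the other hand, (3.6) gives $\Omega|E|\le C\psi^{-\alpha}$. So $\Omega$ is bounded, and $X\to\infty$. We may assume that $\Omega\to\Omega_*$.

Let $\mathcal R$ denote any term bounded by $o(1)(1+\mathcal Y_e^2)+C\psi^{1/20}$. Put $h^\perp=h^\flat+i\Omega wE$. The function $\int wh^\perp d\nu-\varepsilon\theta\int\mu'\kappa^\flat dw$ vanishes at $0$ by (3.6), and its derivative is $i\Omega r$. Together with (3.22), this gives

$$\|h^\perp\|^2=(1-\Omega_*^2)|E|^2+\mathcal R,\qquad E'=m_0+r+o(1)(1+\mathcal Y_e), \tag{3.25}$$

where $m_0=\int h^\perp d\nu$.

*Step 2: Localization near the sheath.* If $\Omega_*\ge1$, then (3.25) gives

$$\|h^\perp\|\le o(1)(1+|E|)+C\psi^{1/40}.$$

Integrating the equation for $E$ from $X$, we get $|E(x)|\le Ce^{o(1)(X-x)}$.

If $\Omega_*<1$, let $m_2=\int w^2h^\flat d\nu$ and $\Theta=\operatorname{Re}\bar Em_2$. We have $m_2'=(1-\Omega^2)E-i\Omega\int wh^\perp d\nu$. Since $\int(w^2-1)^2d\nu\to2$ and $\int w^3d\nu\to0$,

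$$\operatorname{Re}\bar m_0m_2\ge-\tfrac14|m_2-m_0|^2\ge-\tfrac12\|h^\perp\|^2+\mathcal R .$$

With (3.25), this yields

$$\Theta'\ge c\,\mathcal Y_e^2-o(1)-C\psi^{1/20}-C\psi^{-\alpha}|r|,\qquad|\Theta|\le C\mathcal Y_e^2 .$$

Multiply by $e^{-c'|x-y|}$, with $c'$ small, and integrate over $[0,X]$. We obtain

$$\int_0^Xe^{-c'|x-y|}\mathcal Y_e^2\,dx\le o(1)+Ce^{-c'(X-y)} .$$

By the equation for $E$, it follows that $|E(y)|\le o(1)+Ce^{-c'(X-y)/2}$.

In both cases, (3.24) shows that $|E|\ge c$ at some point within a bounded distance of $X$.

*Step 3: The limit.* Translate $X$ to the origin. Along a subsequence, the profiles converge locally uniformly to the limiting profile. The fields are locally bounded, and they are bounded on $x\ge0$ by Lemma 3.6.

In (3.6), the ions and the atom of $\nu$ contribute $o(1)$. By Lemma 3.5, the velocities $|w|\le\eta$ contribute $O(\eta)$. For $|w|>\eta$, the function $h$ is bounded in $L^2(\nu)$ by (3.18), and it solves a differential equation in $x$. So (3.6) shows that the fields are equicontinuous.

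Along a subsequence, $E$ converges locally uniformly to a non zero limit, and $h$ converges weakly on each set $|w|>\eta$. The transport equation, (3.2) and (3.6) pass to the limit.

By Step 2 and (3.25), the limit satisfies $|E-E_\infty|\le Ce^{cx}$, with $E_\infty=0$ unless $\Omega_*=1$. By (3.18) and (3.25), $h\to-iwE_\infty/\Omega_*$ at $-\infty$. This contradicts Lemma 3.11. ∎

*Proof of Theorem 3.1.* By Lemma 3.2 and Propositions 3.10 and 3.12, there is no imaginary eigenvalue for any $\theta\in[0,1]$. For $\theta=0$ there is no eigenvalue in $\operatorname{Re}p>0$. By the deformation of Section 3.1, there is none for $\theta=1$. ∎

## 4. Non linear stability

By a *mild solution* we mean a solution of (1.1)–(1.3) with the following properties:

- $E$ is continuous, and Lipschitz in $x$ locally uniformly in time.
- $f$ and $g$ are bounded, integrable and constant along characteristics.
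- Equation (1.3) holds in time integrated form.

By [4], a unique global solution with a Lipschitz field exists when $f_0,g_0\ge0$ and $|v|^mf_0,\,|v|^mg_0\in BV\cap L^\infty$ for $0\le m\le4$. The proof below does not use that result. Put $\tilde E=E-E^\infty$ and

$$\mathsf d(t)=\|f(t)-f^\infty\|_{L^1}+\|g(t)-g^\infty\|_{L^1}+\|\tilde E(t)\|_{L^\infty}.$$

**Theorem 4.1 (Non linear stability).** *Let $\mu,\varepsilon,L$ be as in Theorem 3.1. There are $\mathsf d_*,\gamma,C>0$ such that every global mild solution with $\mathsf d(0)\le\mathsf d_*$ satisfies*

$$\mathsf d(t)\le Ce^{-\gamma t}\,\mathsf d(0)\qquad(t\ge0).$$

**Remark.** No condition is placed on the support of the perturbation or on the size of its derivatives. The constants in this section depend on $\mu$, $\varepsilon$ and $L$. We do not claim that they are uniform.

### 4.1. Local estimates

The differences $f-f^\infty$ and $g-g^\infty$ solve transport equations with field $E$ and zero inflow. Their sources are multiples of $\tilde E\,\partial_vf^\infty$ and $\tilde E\,\partial_vg^\infty$, which are finite measures.

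Their $L^1$ norms, together with their total outflow, are therefore bounded by $\mathsf d(0)+C\int_0^t\|\tilde E\|_\infty$. For the electrons this is justified by smoothing the jump of $g^\infty$ in the energy variable. The Poisson equation, (1.3) and Grönwall's lemma give

$$\mathsf d(t)\le Ce^{Ct}\,\mathsf d(0). \tag{4.1}$$

As long as $\|\tilde E\|_\infty\le\Phi'(0)/2$, every particle leaves within a fixed time $T_0$. We write $\|\tilde E\|_t=\sup_{[t-T_0,t]}\|\tilde E\|_\infty$. We enlarge $T_0$ when necessary.

**Lemma 4.2.** *Let $t\ge2T_0$, and let $\epsilon=\sup_{[0,t]}\|\tilde E\|_\infty$ be small. Then $\mathsf d(t)\le C\|\tilde E\|_t$, and*

$$\tilde E(t,x)=\tilde E(t,L)-\int_x^L\varrho[\tilde E]\,dy+r_1,\qquad\partial_t\tilde E(t,L)=-\jmath[\tilde E]+r_2 .$$

*Here $\|r_1\|_\infty+|r_2|\le o(1)\|\tilde E\|_t$ as $\epsilon\to0$.*

*Proof.* Extend the fields as constants in $x$ outside $[0,L]$. Along the characteristic through $(t,x,v)$, let $\Delta$ be the work $\int\tilde E\,dx$ since the entrance at $x=0$. For an electron with $v<0$, let $\Delta_1$ be the work since the turning point.

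Define $F_i(w^2/2)=\mu(w)$ and $F_e(w^2/2)=n_0M(w)$. For $t\ge T_0$,

$$f=F_i\big(\tfrac{v^2}2-\Phi-\Delta\big)\mathbf 1_{v>0},\qquad g=F_e\big(\tfrac{v^2}2+\Phi+\Delta\big)\,\mathbf 1\big\{v\ge0\ \text{ or }\ \tfrac{v^2}2+\Phi+\Delta_1<\Phi_L\big\}.$$

The only states that matter are ions with energy near the support of $F_i$, and electrons with $v\ge0$ or with energy at most $\Phi_L+1$. Their paths have bounded length and duration. So $|\Delta|+|\Delta_1|\le C\|\tilde E\|_t$.

It follows that $\mathsf d(t)\le C\|\tilde E\|_t$. The Poisson equation also gives $\|\partial_x\tilde E(t)\|_\infty\le C\|\tilde E\|_t^{1/2}$.

Now let $t\ge2T_0$. The perturbed and stationary characteristics differ by $O(\|\tilde E\|_t)$. The mismatch of their endpoints corresponds to a path of length $O(\|\tilde E\|_t)$. Since $\|\partial_x\tilde E\|_\infty\le C\epsilon^{1/2}$, the works $\Delta$ and $\Delta_1$ equal their values on stationary characteristics up to $o(1)\|\tilde E\|_t$.

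Expanding $F_i$ and $F_e$ gives the linearized wall current and the regular part of the linearized charge, with the stated error.

It remains to treat the indicator function in $g$. For $x\le L-\eta$, it differs from the stationary one only where $|v+v_c|\le C_\eta\|\tilde E\|_t$. Its contribution to the electron density is

$$-\frac{\varepsilon j}{v_c}\,\Delta_1^{\mathrm{sep}}+o(1)\|\tilde E\|_t ,$$

where $\Delta_1^{\mathrm{sep}}$ is the work along the stationary trajectory issued from $(L,0)$. This is the term given by the atom of $\nu$.

For $x>L-\eta$, the exact and linear contributions are both at most $C\|\tilde E\|_t/v_c$. Their integrals in $x$ are $O(\eta^{1/2})\|\tilde E\|_t$. Let $\epsilon\to0$, and then $\eta\to0$. ∎

### 4.2. The continuation argument

We use the operator valued Paley–Wiener lemma [11, Chapter 0]. Let $K$ be a Bochner integrable kernel on $\mathbb R_+$ with values in the bounded operators on a Banach space. If $1-\hat K(p)$ is invertible for $\operatorname{Re}p\ge0$, then the equation $R=K+K*R$ has an integrable solution $R$.

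*Proof of Theorem 4.1.* Take $\theta=1$. By Theorem 3.1 and Section 3.1, there is $\gamma\in(0,1/2)$ such that $1-\hat{\mathcal K}(p)$ is invertible for $\operatorname{Re}p\ge-\gamma$. Apply the Paley–Wiener lemma to $e^{\gamma s}\mathcal K(s)$. It shows that $\tilde E=\mathcal K*\tilde E+\mathsf F$ implies

$$\mathcal M(t):=\sup_{s\le t}e^{\gamma s}\|\tilde E(s)\|_\infty\le C\sup_{s\le t}e^{\gamma s}\|\mathsf F(s)\|_\infty .$$

By (3.5), our solution satisfies this equation with

$$\mathsf F=e^{-t}\tilde E(0,L)+\int_0^te^{s-t}r_2(s)\,ds+r_1 .$$

For $t\le2T_0$, the estimate (4.1) and the bound on the outflow give $\|r_1\|_\infty+\int_0^t|r_2|\le C\mathsf d(0)$. For later times we use Lemma 4.2. As long as $\mathcal M(t)\le\epsilon$, we obtain

$$\mathcal M(t)\le C\,\mathsf d(0)+o(1)\,\mathcal M(t).$$

Fix $\epsilon$ so that the last factor is at most $1/2$. Then choose $\mathsf d_*$ so that $2C\mathsf d_*<\epsilon$. By continuity, $\mathcal M(t)\le2C\mathsf d(0)$ for all $t$. Lemma 4.2 and (4.1) give the decay of $\mathsf d$. ∎
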